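\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Rp}{\R^{n\times n}_+}
\newcommand{\Def}{W^{1,p,-q}_+(\Omega;\R^n)}
\newcommand{\GY}{\mathcal{GY}}
\newcommand{\K}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\len}{length}

\title{Gradient Young measures generated by bi-Sobolev homeomorphisms in the plane and by bi-Lipschitz maps in any dimension}
\author{Claude}
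\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the Young measures generated by gradients of orientation-preserving planar homeomorphisms that are bounded in $W^{1,p}$ and have inverses bounded in $W^{1,q}$, for all $2\le p,q<\infty$. We do the same for bi-Lipschitz maps in every dimension. These measures are exactly the classical gradient Young measures that satisfy a moment or support condition and whose underlying deformation is a homeomorphism of the same class. The statement fails for $p<2$. As an application, Morrey's quasiconvexity is equivalent to weak lower semicontinuity, and yields minimizers, for planar stored energies comparable to $|F|^p+|F^{-1}|^q\det F$ with $q>2$. Such energies blow up as $\det F\to0$. The main tool is a Lipschitz truncation that keeps a planar homeomorphism injective and controls its inverse pointwise.
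\end{abstract}

\section{Introduction}

We ask which oscillations can be produced by gradients of injective, orientation-preserving maps. Such maps are the deformations of nonlinear elasticity. Let $\Omega\subset\R^n$ be a bounded Lipschitz domain. As in \cite{ball81,BK}, we require integrability both of a deformation and of its inverse, and set
\begin{align*}
\Def=\big\{&y:\Omega\to y(\Omega)\subset\R^n\text{ an orientation-preserving homeomorphism};\\
&y\in W^{1,p}(\Omega;\R^n),\ y^{-1}\in W^{1,q}(y(\Omega);\R^n)\big\}.
\end{align*}
For $p=q=\infty$ this stands for the orientation-preserving bi-Lipschitz maps. Equilibria are sought as minimizers of
\begin{equation}\label{J}
J(y)=\int_\Omega W(\nabla y)\,dx,
\end{equation}
where the stored energy is infinite on matrices with nonpositive determinant and
\begin{equation}\label{blowup}
W(F)\to+\infty\quad\text{as}\quad\det F\to0_+.
\end{equation}
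Problem~1 in Ball's list \cite{ball02} asks whether minimizers exist when such a $W$ is quasiconvex.

Bene\v sov\'a and Kru\v z\'\i k \cite{BK} characterized the Young measures generated by deformations when $n=2$ and $p=q=\infty$. Their criterion is a Jensen inequality for an envelope defined by bi-Lipschitz test maps. They left finite exponents open, since their construction would need a description of the traces of $W^{1,p,-p}_+$. We treat the two regimes
\[
\text{(A)}\quad n=2,\quad 2\le p,q<\infty;\qquad\qquad\text{(B)}\quad n\ge2,\quad p=q=\infty.
\]
In both, no new Jensen inequality is needed. A gradient Young measure in the sense of Kinderlehrer and Pedregal is generated by deformations as soon as its underlying map is a deformation and it satisfies the obvious moment or support condition (Theorem~\ref{main}).

\begin{remark}[Quasiconvexity]
With $B$ the unit ball, $W$ is quasiconvex if
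\begin{equation}\label{qc}
W(A)\le\fint_BW(\nabla\varphi)\,dx
\end{equation}
for every matrix $A$ and every Lipschitz map $\varphi$ equal to $Ax$ outside $B$. This is necessary for weak lower semicontinuity of \eqref{J}. The classical proofs of sufficiency \cite{AF} assume $W(F)\le C(1+|F|^p)$, which excludes \eqref{blowup}.
\end{remark}

\begin{remark}[Growth conditions]
The density that belongs to $\Def$ is
\begin{equation}\label{Psi}
\Psi(F)=|F|^p+|F^{-1}|^q\det F\quad\text{if }\det F>0,\qquad\Psi(F)=+\infty\quad\text{otherwise}.
\end{equation}
In the plane $\Psi(F)\ge(\det F)^{1-q/2}$, so \eqref{blowup} holds for $q>2$. For $p=q\ge4$, being comparable to $\Psi$ is the growth condition proposed in the introduction of \cite{BK}. Theorem~\ref{ball} solves Ball's problem in the plane for all energies comparable to $\Psi$ with $p\ge2$, $q>2$.
\end{remark}

Astala and Faraco \cite{AsFa} described the Young measures of planar quasiregular maps, and Bene\v sov\'a and Kampschulte \cite{BKa} those of planar quasiconformal maps. Both works assume bounded distortion. Koumatos, Rindler and Wiedemann \cite{KRW} treated positive determinants for $p<n$, without injectivity. For energies with \eqref{blowup}, Conti and Dolzmann \cite{CD} obtained relaxation theorems when the quasiconvex envelope is polyconvex. Astala, Faraco, Guerra, Koski and Kristensen \cite{A5a,A5b} proved planar lower semicontinuity theorems under a strengthening of \eqref{qc}, called principal quasiconvexity. We know of no earlier characterization for bi-Sobolev maps with finite exponents, or for bi-Lipschitz maps with $n\ge3$.

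The difficulty is that injectivity does not survive convex combinations or mollification. We replace the cut-off at the boundary by an injective form of the Lipschitz truncation of Acerbi and Fusco \cite{AF}. In the plane, we redraw a Whitney grid along hyperbolic geodesics of the image, and fill in its cells by a pointwise version of Kovalev's extension theorem \cite{Ko1,Ko2}. The resulting bounds are linear, which is what finite exponents require. In regime (B) we glue local bi-Lipschitz approximations by Sullivan's theorem, in the manner of Tukia and V\"ais\"al\"a \cite{TV,TV2}. We also borrow the correction by a Beltrami equation from \cite{AsFa,A5a}, and the insertion of microstructure by composition from \cite{CD}.

Section~\ref{prelim} collects notation and known theorems, and Section~\ref{results} states the results. They are proved in Section~\ref{proofs} from the truncation theorems of Section~\ref{trunc}.

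\section{Preliminaries}\label{prelim}

Matrices carry the operator norm. We write $\Rp=\{F:\det F>0\}$ and
\[
R_\varrho=\{F\in\Rp:\ |F|\le\varrho,\ |F^{-1}|\le\varrho\}.
\]
This compact set is described by inequalities that are convex in the minors:
\begin{equation}\label{poly}
|F|\le\varrho,\qquad|\operatorname{cof}F|\le\varrho\det F,\qquad\det F\ge\varrho^{-n}.
\end{equation}
For $n=2$ let $\K(F)=|F|^2/\det F=|F^{-1}|^2\det F$ on $\R^{2\times2}_+$, and $\K=+\infty$ elsewhere. Then $\K\le1+\Psi$ in regime (A). An injective map is $L$-bi-Lipschitz if it and its inverse are $L$-Lipschitz.

\begin{definition}
A sequence $\{y_k\}$ is bounded in $\Def$ if it is bounded in $W^{1,p}$ and, in addition, the norms $\|\nabla y_k^{-1}\|_{L^q(y_k(\Omega))}$ are bounded in regime (A), or the bi-Lipschitz constants are bounded in regime (B). It converges weakly in this class if it is bounded and converges weakly in $W^{1,p}$ (weakly$^*$ if $p=\infty$) to an element of the class.
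\end{definition}

Planar $W^{1,2}$-homeomorphisms are differentiable a.e.\ and map null sets to null sets. Bounded families of them are locally equicontinuous; see \cite{HK} for these facts. Hence in regime (A) every deformation satisfies $\det\nabla y>0$ a.e.\ and
\begin{equation}\label{change}
\int_Z\Psi(\nabla y)\,dx=\int_Z|\nabla y|^p\,dx+\int_{y(Z)}|\nabla y^{-1}|^q\,dw\qquad\text{for measurable }Z\subset\Omega.
\end{equation}

Let $Mh$ be the centered maximal function of $|h|$, and $M^2h=M(Mh)$. The operator $M$ is of weak type $(1,1)$ and bounded on $L^s$ for $s>1$. Consequently, if the $h_k$ vanish outside $B$ and $\{|h_k|^s\}$ is equi-integrable, then $\{(M^2h_k)^s\}$ is equi-integrable on bounded sets: split $h_k$ into a bounded part and a part that is small in $L^s$.

The Whitney cubes of an open set $U\ne\R^n$ are the maximal closed dyadic cubes $Q$ with $\dist(Q,U^c)\ge10\diam Q$. They cover $U$. We write $sQ$ for the concentric open cube dilated by $s$. On $2Q$ the function $\delta=\dist(\cdot,U^c)$ is comparable to $\diam Q$.

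\begin{theorem}\label{planar}
\begin{enumerate}
\item[(i)] {\rm\cite{IS}} Let $u\in W^{1,2}(\Omega;\R^2)$ be nonconstant, with $|\nabla u|^2\le k\det\nabla u$ a.e.\ for some $1\le k\in L^1(\Omega)$. Then $u$ is a homeomorphism followed by a holomorphic function. In particular, $u$ is discrete and its local degrees are nonzero.
\item[(ii)] {\rm\cite{Mu}} If $V\subset\R^2$ is open, $\{h_k\}$ is bounded in $W^{1,2}(V;\R^2)$ and $\det\nabla h_k\ge0$, then $\det\nabla h_k\,\log(2+\det\nabla h_k)$ is bounded in $L^1_{\rm loc}(V)$.
\item[(iii)] {\rm\cite[Ch.~5]{AIM}} If $\mu:\mathbb C\to\mathbb C$ is measurable with compact support and $\|\mu\|_\infty<1$, there is a quasiconformal homeomorphism $f$ of $\mathbb C$ with $\bar\partial f=\mu\,\partial f$ and $f(z)=z+O(1/z)$ at infinity.
\end{enumerate}
\end{theorem}

\begin{theorem}[Reshetnyak; see \cite{Ri}]\label{resh}
A Lipschitz map $h:\R^n\to\R^n$ with $\nabla h\in R_\varrho$ a.e.\ is open and discrete, and its local degrees are positive. If it is injective, it is a $\varrho$-bi-Lipschitz homeomorphism onto $\R^n$.
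\end{theorem}

\begin{theorem}[Sullivan \cite{Su}, in the quantitative form of {\cite[Section 3]{TV}}; see also {\cite[Proposition 6.1]{Al}}]\label{sullivan}
Let $O\subset\R^n$ be open, $K\subset O$ compact and $L\ge1$. There is $L'=L'(O,K,L)$ such that for every $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. Every $L$-bi-Lipschitz map $h:O\to\R^n$ with $\sup|h-\id|\le\varepsilon'$ agrees on $K$ with an $L'$-bi-Lipschitz homeomorphism $H$ of $\R^n$ satisfying $\sup|H-\id|\le\varepsilon$.
\end{theorem}

\subsection{Young measures}

A Young measure $\nu=\{\nu_x\}_{x\in\Omega}$ is a weakly$^*$ measurable family of probability measures on $\R^{n\times n}$. Its barycenter is $\bar\nu_x=\int F\,\nu_x(dF)$. A sequence $\{F_k\}$ generates $\nu$ if $\xi(F_k)\to\la\nu_x,\xi\ra$ weakly$^*$ in $L^\infty(\Omega)$ for all $\xi\in C_0(\R^{n\times n})$. For a single probability measure $\nu$, we say that $F_k\to\nu$ \emph{in law} if $\fint_B\xi(F_k)\to\la\nu,\xi\ra$ for all such $\xi$.

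We use the following standard facts in both settings. Let $\xi\ge0$ be a Borel function that is continuous on an open set carrying the limit measure.
\begin{itemize}
\item The lower limit of the integrals of $\xi(F_k)$ is at least the corresponding integral of $\la\nu,\xi\ra$.
\item If the latter is finite, the integrals converge to it if and only if $\{\xi(F_k)\}$ is equi-integrable.
\item If it is finite, then $\{\min(\xi(F_k),t_k)\}$ is equi-integrable whenever $t_k\to\infty$ slowly enough. Moreover, $|\{\xi(F_k)>t_k\}|\to0$.
\end{itemize}
Let $\GY^p(\Omega)$ be the set of Young measures generated by gradients of bounded sequences in $W^{1,p}(\Omega;\R^n)$.

\begin{theorem}[\cite{KP1,KP2,FMP}]\label{KP}
Let $1<p\le\infty$. Then $\nu\in\GY^p(\Omega)$ if and only if the following hold: $\bar\nu$ is the gradient of a $W^{1,p}$-map; $\nu$ has a finite $p$-th moment (uniformly bounded support if $p=\infty$); and, for a.e.\ $x$, $\xi(\bar\nu_x)\le\la\nu_x,\xi\ra$ for all real-valued quasiconvex $\xi$, with $|\xi|\le C(1+|\cdot|^p)$ if $p<\infty$.

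In this case almost every $\nu_a$ is a \emph{homogeneous $W^{1,p}$-gradient Young measure}. This means that, with $A=\bar\nu_a$, there are maps $u_k$ equal to $Ax$ outside $B$ such that $u_k\to Ax$ weakly$^{(*)}$ in $W^{1,p}(2B;\R^n)$ and $\nabla u_k\to\nu_a$ in law, with $\{|\nabla u_k|^p\}$ equi-integrable if $p<\infty$.
\end{theorem}

In particular, for $p\ge n$ the minors of $\bar\nu_a$ are the $\nu_a$-averages of the minors.

\section{Main results}\label{results}

Let $\GY^{p,-q}_+(\Omega)$ be the set of Young measures generated by gradients of bounded sequences in $\Def$ whose weak limit is not constant. The last requirement is automatic unless $q=2$, when it excludes sequences such as $x/k$.

\begin{theorem}\label{main}
In each of the regimes {\rm(A)} and {\rm(B)}, a Young measure $\nu$ belongs to $\GY^{p,-q}_+(\Omega)$ if and only if
\begin{gather}
\nu\in\GY^p(\Omega),\label{c1}\\
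\bar\nu=\nabla u\quad\text{for some }u\in\Def,\label{c2}\\
\int_\Omega\la\nu_x,\Psi\ra\,dx<\infty\ \text{ in {\rm(A)}},\qquad\operatorname{supp}\nu_x\subset R_\varrho\ \text{ for some $\varrho$ and a.e.\ $x$ in {\rm(B)}}.\label{c3}
\end{gather}
The generating sequence can then be taken of the form $u\circ\phi_j$, where $\phi_j$ is a bi-Lipschitz homeomorphism of $\Omega$ that equals the identity outside a compact subset. In regime {\rm(A)} it can also be arranged that $\{\Psi(\nabla(u\circ\phi_j))\}$ is equi-integrable.
\end{theorem}

\begin{definition}[\cite{BK}]
A continuous function $W:\Rp\to\R$ is bi-quasiconvex if \eqref{qc} holds for all $A\in\Rp$ and all bi-Lipschitz maps $\varphi$ of $\R^n$ equal to $Ax$ outside $B$.
\end{definition}

\begin{corollary}\label{lsc}
Let $W:\Rp\to[0,\infty)$ be continuous. In regime {\rm(A)} assume also $W\le C(1+\Psi)$. Then $J$ is sequentially weakly lower semicontinuous on $\Def$ if and only if $W$ is bi-quasiconvex.
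\end{corollary}

Under two-sided bounds, injectivity need not be assumed at all.

\begin{theorem}\label{ball}
Let $n=2$, $2\le p<\infty$ and $2<q<\infty$. Let $W$ be continuous on $\R^{2\times2}_+$ and equal to $+\infty$ elsewhere, and suppose that
\[
c\,\Psi-C\le W\le C(1+\Psi)\qquad\text{for some }c,C>0.
\]
The following are equivalent:
\begin{enumerate}
\item[(a)] $W$ is quasiconvex;
\item[(b)] $W$ is bi-quasiconvex;
\item[(c)] $J$ is sequentially weakly lower semicontinuous on $W^{1,p}(\Omega;\R^2)$.
\end{enumerate}
Assume that they hold. Let $\Gamma\subset\partial\Omega$ have positive length and let $J(u_0)<\infty$. Then $J$ attains its minimum on
\[
\mathcal A=\{y\in W^{1,p}(\Omega;\R^2):\ y=u_0\text{ on }\Gamma\}.
\]
It also attains its minimum on $\mathcal A\cap W^{1,p,-q}_+(\Omega;\R^2)$ whenever this set is nonempty.
\end{theorem}

\begin{remark}[The bound $p\ge2$ is sharp]
Let $1<p<2$. We build a staircase laminate in the style of \cite{Fa}; compare \cite{KRW}. Split $I$ into $\diag(2,1)$ and $\diag(-2,1)$, and the latter into $\diag(-2,-1)$ and $\diag(-2,2)$. For $m\ge2$, split $\diag(-m,m)$ into $\diag(-m,-1)$ and $\diag(-m,m+1)$, and the latter into $\diag(1,m+1)$ and $\diag(-m-1,m+1)$. In these last two splittings the second matrix gets the weight $\frac{m+1}{m+2}$, so the mass that reaches $\diag(-m,m)$ is $O(m^{-2})$.

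The limit $\nu$ has barycenter $I$ and a finite $p$-th moment. Jensen's inequality passes to the limit because $m^{p-2}\to0$. On the support of $\nu$ we have $|F^{-1}|=1$ and $2\le\det F=|F|$. Thus \eqref{c1}--\eqref{c3} hold for every finite $q$, with $u=\id$.

Suppose that orientation-preserving homeomorphisms $y_k\rightharpoonup\id$ in $W^{1,p}$ generated $\nu$. A subsequence would converge uniformly on the boundary of some disc $B'\Subset\Omega$. Then $2|B'|\le\liminf\int_{B'}\det\nabla y_k\le\liminf|y_k(B')|=|B'|$, which is absurd.
\end{remark}

\begin{remark}[What is not covered]
We do not treat finite exponents for $n\ge3$, nor energies comparable to $|F|^p+h(\det F)$. The first would call for a truncation with linear bounds in higher dimensions, and the second for one that also bounds the Jacobian from below. Ball's problem is not settled here in these cases.
\end{remark}

\section{Proofs}\label{proofs}

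\subsection{Proof of Theorem \ref{main}: necessity}\label{nec}

Let $\{y_k\}$ be bounded in $\Def$ and converge weakly to a nonconstant $u$, and let $\{\nabla y_k\}$ generate $\nu$. Then \eqref{c1} holds and $\bar\nu=\nabla u$. In regime (B) the gradients lie in a fixed $R_\varrho$, which gives \eqref{c3}. The limit $u$ is bi-Lipschitz, and it preserves orientation by \eqref{poly}.

Consider regime (A). The convergence $y_k\to u$ is locally uniform. Put $g(F,t)=|F|^2/t$ for $t>0$, $g(0,0)=0$, and $g=+\infty$ otherwise. This function is convex and lower semicontinuous. Since $\det\nabla u=\la\nu_x,\det\ra$,
\[
\int_\Omega g(\nabla u,\det\nabla u)\le\int_\Omega\int g(F,\det F)\,\nu_x(dF)\,dx\le\liminf_k\int_\Omega\K(\nabla y_k)<\infty .
\]
So Theorem~\ref{planar}(i) applies to $u$. If $u(a)=u(a')$ with $a\neq a'$, then $u$ has nonzero degree at this value on two small disjoint discs about $a$ and $a'$. The same then holds for $y_k$ when $k$ is large, contradicting injectivity. Hence $u$ is an orientation-preserving homeomorphism onto its image.

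By the stability of the degree, every open $V\Subset u(\Omega)$ lies in $y_k(\Omega)$ for large $k$, and $y_k^{-1}\to u^{-1}$ uniformly on $V$. It follows that $u^{-1}\in W^{1,q}(u(\Omega);\R^2)$, which proves \eqref{c2}. Apply Theorem~\ref{planar}(ii) to $y_k^{-1}$ on $V$ and change variables. This shows that $\log(2+1/\det\nabla y_k)$ is bounded in $L^1_{\rm loc}(\Omega)$. Thus $\nu_x$ is carried by $\R^{2\times2}_+$ for a.e.\ $x$. As $\Psi$ is continuous there, \eqref{c3} follows from \eqref{change}. \qed

\subsection{Proof of Theorem \ref{main}: sufficiency}

We begin with homogeneous measures.

\begin{proposition}\label{hom}
Let $\nu$ be a homogeneous $W^{1,p}$-gradient Young measure with barycenter $A$. Assume $\la\nu,\Psi\ra<\infty$ in regime {\rm(A)}, and $\operatorname{supp}\nu\subset R_\varrho$ in regime {\rm(B)}. Then $\det A>0$, and there are bi-Lipschitz maps $v_k$ of $\R^n$, equal to $Ax$ outside $B$, such that $\nabla v_k\to\nu$ in law. In regime {\rm(A)}, $\{\Psi(\nabla v_k)\}$ is equi-integrable on $B$. In regime {\rm(B)}, the bi-Lipschitz constants are bounded in terms of $n$ and $\varrho$.
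\end{proposition}

Note that $\det A=\la\nu,\det\ra>0$. It suffices to obtain $v_k=Ax$ outside $r_kB$ for some $r_k\to1$, with equi-integrability on $2B$, since we may then pass to $v_k(r_kx)/r_k$. Let $u_k$ be as in Theorem~\ref{KP}.

\begin{proof}[Proof in regime {\rm(A)}]
After composing with $A^{-1}$ we may assume $A=I$.

\emph{Step 1: passing to homeomorphisms} (following \cite{AsFa,A5a}). Since $\la\nu,\K\ra<\infty$, there are $t_k\to\infty$ such that the sets $T_k=\{x\in B:\K(\nabla u_k)\le t_k\}$ satisfy
\[
|B\setminus T_k|\to0,\qquad\sup_k\int_{T_k}\K(\nabla u_k)<\infty .
\]
Let $\mu_k=\bar\partial u_k/\partial u_k$ on $T_k$ and $\mu_k=0$ elsewhere. Let $f_k$ be given by Theorem~\ref{planar}(iii). Then $\int_B\K(\nabla f_k)$ is bounded. The difference $h_k=f_k-u_k$ has $\nabla h_k\in L^2(\mathbb C)$, so $\|\partial h_k\|_2=\|\bar\partial h_k\|_2$. It solves
\[
\bar\partial h_k=\mu_k\,\partial h_k-1_{B\setminus T_k}\,\bar\partial u_k ,
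\]
and the two terms on the right live on disjoint sets. Therefore
\[
\int_{\mathbb C}(1-|\mu_k|^2)|\partial h_k|^2=\int_{B\setminus T_k}|\bar\partial u_k|^2\to0 .
\]
Since $(1-|\mu_k|^2)^{-1}\le\K(\nabla f_k)$, the Cauchy--Schwarz inequality gives $\partial h_k\to0$ in $L^1(B)$. The equation then gives $\bar\partial h_k\to0$ in $L^1(B)$, so $\nabla f_k\to\nu$ in law.

Outside $\bar B$ the map $f_k$ is holomorphic and $f_k'-1\to0$ in $L^2$. Hence $f_k\to\id$ in $C^1_{\rm loc}(\mathbb C\setminus\bar B)$. Take cut-off functions $\eta_k$ that equal $1$ near $\bar B$ and vanish outside $r_kB$. If $r_k\to1$ slowly, we can arrange that $\id+\eta_k(f_k-\id)$ has gradient within $1/2$ of $I$ on the closure of $\{\eta_k\ne1\}$. This map is a local homeomorphism and equals the identity near infinity, so it is a homeomorphism. After a dilation we obtain quasiconformal maps, again called $f_k$, with
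\begin{equation}\label{fk}
f_k=\id\text{ outside }B,\qquad\nabla f_k\to\nu\text{ in law},\qquad\int_B|\nabla f_k^{-1}|^2=\int_B\K(\nabla f_k)\le C.
\end{equation}

\emph{Step 2: splitting the gradients.} We have $\fint_B\det\nabla f_k=1=\la\nu,\det\ra$, so the Jacobians are equi-integrable. Their limit law has no atom at $0$. Hence, for measurable $Z_k\subset B$,
\begin{equation}\label{small}
|Z_k|\to0\quad\Longleftrightarrow\quad|f_k(Z_k)|\to0 .
\end{equation}
By \eqref{fk}, the functions $|\nabla f_k|=(\K(\nabla f_k)\det\nabla f_k)^{1/2}$ are equi-integrable as well.

Choose $s_k\to\infty$ so slowly that $1_{G_k}\Psi(\nabla f_k)$ is equi-integrable, where $G_k=\{x\in B:\Psi(\nabla f_k)\le s_k\}$. Then $|B\setminus G_k|\to0$. Put
\[
a_k=1_{G_k}|\nabla f_k|,\quad b_k=1_{B\setminus G_k}|\nabla f_k|,\quad a_k^*=1_{f_k(G_k)}|\nabla f_k^{-1}|,\quad b_k^*=1_{f_k(B\setminus G_k)}|\nabla f_k^{-1}|.
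\]
By a change of variables and \eqref{small}, both $\{a_k^p\}$ and $\{(a_k^*)^q\}$ are equi-integrable. Moreover $\|b_k\|_1\to0$, and $\|b_k^*\|_{3/2}\to0$ by \eqref{fk}, \eqref{small} and H\"older's inequality.

\emph{Step 3: truncation.} The maximal inequalities give
\[
\int\min(\lambda,Mb_k)^p\le C\lambda^{p-1}\|b_k\|_1,\qquad\int\min(\lambda,M^2b_k^*)^q\le C\lambda^{q-3/2}\|b^*_k\|_{3/2}^{3/2}.
\]
Choose $\lambda=\lambda_k\to\infty$ so slowly that both right-hand sides tend to zero. Corollary~\ref{two} provides bi-Lipschitz maps $v_k$ with
\begin{align*}
|\nabla v_k|&\le C\big(1+M^2a_k+M(\min(\lambda_k,Mb_k))\big),\\
|\nabla v_k^{-1}|&\le C\big(1+M^2a_k^*+\min(\lambda_k,M^2b_k^*)\big).
\end{align*}
So $|\nabla v_k|^p$ and $|\nabla v_k^{-1}|^q$ are equi-integrable on $2B$.

The maps $v_k$ and $f_k$ agree outside $\{M\nabla f_k>\lambda_k\}\cup f_k^{-1}(\{M^2\nabla f_k^{-1}>\lambda_k\})$. The measure of this set tends to zero, by the maximal inequalities and \eqref{small}. For each $r>1$, the functions $M\nabla f_k$ and $M^2\nabla f_k^{-1}$ are bounded outside $rB$, uniformly in $k$. The set therefore lies in $r_kB$ for some $r_k\to1$. Thus $\nabla v_k\to\nu$ in law and $v_k=\id$ outside $r_kB$. Finally, \eqref{change} and the bound $|v_k(Z)|\le\int_Z|\nabla v_k|^2$ show that $\{\Psi(\nabla v_k)\}$ is equi-integrable on $2B$.
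\end{proof}

\begin{proof}[Proof in regime {\rm(B)}]
By \eqref{poly}, $A\in R_\varrho$. The $u_k$ have a common Lipschitz constant and converge uniformly to $Ax$. Let $Z_k$ be the set of points $x$ such that $u_k(x')=u_k(x)$ for some $x'\ne x$. It is contained in $\bar B\cup A^{-1}u_k(\bar B)$, hence in $r_kB$ for some $r_k\to1$.

Let $N_k(w)$ be the number of preimages of $w$ under $u_k$. By degree theory $N_k\ge1$. The determinant is a null Lagrangian, so the area formula gives
\[
\int_{Z_k}|\det\nabla u_k|=\int_{\{N_k\ge2\}}N_k\le2\int_{\R^n}(N_k-1)=2\int_B\big(|\det\nabla u_k|-\det\nabla u_k\big)\to0 .
\]
Outside a set of vanishing measure, $\det\nabla u_k\ge\varrho^{-n}/2$. Therefore $|Z_k|\to0$.

Thus $b_k=\dist(\nabla u_k,R_\varrho)+1_{Z_k}$ vanishes outside $r_kB$ and tends to zero in $L^1$. For fixed $\eta>0$, the sets $\{Mb_k>\eta\}$ have measure tending to zero and lie in balls $r_k'B$ with $r_k'\to1$. Theorem~\ref{high} gives the required maps $v_k$.
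\end{proof}

\begin{proof}[Proof of sufficiency]
Assume \eqref{c1}--\eqref{c3}. Let $\{\xi_i\}_{i\ge1}$ be dense in $C_0(\R^{n\times n})$. Put $\xi_0=\Psi$ in regime (A) and $\xi_0=0$ in regime (B), and fix $j\in\mathbb N$. Almost every $a\in\Omega$ is a Lebesgue point of $\nabla u$, of $\xi_0(\nabla u)$ and of all functions $x\mapsto\la\nu_x,\xi_i\ra$, and is such that Proposition~\ref{hom} applies to $\nu_a$ with $A=\nabla u(a)$. For such $a$, take a map $v$ from that proposition with
\[
\Big|\fint_B\xi_i(\nabla v)-\la\nu_a,\xi_i\ra\Big|<\frac1j,\qquad0\le i\le j.
\]
Set $\phi=A^{-1}v$ and $\phi_{a,r}(x)=a+r\phi((x-a)/r)$. Then
\[
\nabla(u\circ\phi_{a,r})(a+rx)=\nabla u(a+r\phi(x))\,\nabla\phi(x).
\]
As $\phi$ is a fixed bi-Lipschitz map of $B$, this converges in measure to $\nabla v$ as $r\to0$. In regime (A) we have $\Psi(F\nabla\phi)\le C_\phi\Psi(F)$, and $\Psi(\nabla u(a+r\phi))\to\Psi(A)$ in $L^1(B)$. Hence, for all sufficiently small $r<1/j$,
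\[
\Big|\fint_{B(a,r)}\big(\xi_i(\nabla(u\circ\phi_{a,r}))-\la\nu_x,\xi_i\ra\big)\,dx\Big|<\frac2j,\qquad0\le i\le j.
\]

By Vitali's theorem there are finitely many disjoint closed balls of this kind in $\Omega$ such that the integral of $1+\xi_0(\nabla u)+\la\nu_x,\xi_0\ra$ over the rest of $\Omega$ is less than $1/j$. Let $\phi_j=\phi_{a,r}$ on each of these balls and $\phi_j=\id$ elsewhere. Then $u\circ\phi_j\in\Def$, and the gradients of these maps generate $\nu$.

In regime (A), $\int_\Omega\Psi(\nabla(u\circ\phi_j))\to\int_\Omega\la\nu_x,\Psi\ra\,dx$, which gives boundedness and equi-integrability. In regime (B), the bi-Lipschitz constant of $\phi_j$ is bounded in terms of $n$ and $\varrho$. In both cases the weak limit is $u$, because $\phi_j\to\id$ uniformly.
\end{proof}

\subsection{Proofs of Corollary \ref{lsc} and Theorem \ref{ball}}

Let $W$ be bi-quasiconvex, with $|W|\le C(1+\Psi)$ in regime (A). For $\nu$ and $v_k$ as in Proposition~\ref{hom},
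\begin{equation}\label{jensen}
W(A)\le\lim_k\fint_BW(\nabla v_k)=\la\nu,W\ra .
\end{equation}

\begin{proof}[Proof of Corollary \ref{lsc}]
Let $y_k\to y$ weakly in $\Def$. Pass to a subsequence along which $J(y_k)$ tends to its lower limit and $\nabla y_k$ generates a Young measure $\nu$. By Theorem~\ref{main}, $\nu$ satisfies \eqref{c3}. So \eqref{jensen} applies to almost every $\nu_x$, and
\begin{equation}\label{chain}
J(y)\le\int_\Omega\la\nu_x,W\ra\,dx\le\liminf_kJ(y_k).
\end{equation}

Conversely, let $\varphi$ be a test map in \eqref{qc}. Fill $\Omega$, up to measure $1/k$, by finitely many disjoint balls $B(a,r)$ with $r<1/k$. Put $y_k=Aa+r\varphi((x-a)/r)$ on these balls and $y_k=Ax$ elsewhere. Then $y_k\to Ax$ weakly and $J(y_k)\to|\Omega|\fint_BW(\nabla\varphi)$. Lower semicontinuity gives \eqref{qc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ball}]
Clearly (a) implies (b). If the right-hand side of \eqref{qc} is finite, then $\det A>0$, and the preceding construction shows that (c) implies (a).

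Assume (b). Since $q>2$, the function $W$ is lower semicontinuous on all of $\R^{2\times2}$, and it is bounded below. Let $y_k\rightharpoonup y$ in $W^{1,p}$ with bounded energies, and suppose that $\nabla y_k$ generates $\nu$. Then the second inequality in \eqref{chain} holds. The lower bound on $W$ now gives $\la\nu_x,\Psi\ra<\infty$ a.e. Proposition~\ref{hom} does not require the $y_k$ to be injective, so \eqref{jensen} yields the first inequality. This proves (c).

By Poincar\'e's inequality, a minimizing sequence in $\mathcal A$ is bounded in $W^{1,p}$. Its weak cluster points lie in $\mathcal A$ and are minimizers. A minimizing sequence in $\mathcal A\cap W^{1,p,-q}_+(\Omega;\R^2)$ is bounded in the latter class by \eqref{change}. Its cluster points have finite energy, so they are nonconstant. They belong to the class by Section~\ref{nec}.
\end{proof}

\section{Truncation techniques preserving injectivity}\label{trunc}

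\subsection{The plane}

In this subsection all constants are absolute.

\begin{theorem}\label{one}
Let $f$ be an orientation-preserving homeomorphism of $\R^2$ with $f,f^{-1}\in W^{1,1}_{\rm loc}$ and $M\nabla f^{-1}\in L^1_{\rm loc}$. Let $\lambda>0$ be such that $G=\{M\nabla f\le\lambda\}$ is nonempty. Then there is a Lipschitz orientation-preserving homeomorphism $g$ of $\R^2$ such that $g=f$ on $G$, $g^{-1}\in W^{1,1}_{\rm loc}$, and
\[
|\nabla g|\le C\min(\lambda,M\nabla f),\qquad|\nabla g^{-1}|\le C\,M\nabla f^{-1}\qquad\text{a.e.}
\]
\end{theorem}

\begin{corollary}\label{two}
If in addition $G^*=\{M^2\nabla f^{-1}\le\lambda\}$ is nonempty, there is a $C\lambda$-bi-Lipschitz orientation-preserving homeomorphism $v$ of $\R^2$ such that $v=f$ on $G\cap f^{-1}(G^*)$ and
\[
|\nabla v|\le C\,M\big(\min(\lambda,M\nabla f)\big),\qquad|\nabla v^{-1}|\le C\min(\lambda,M^2\nabla f^{-1})\qquad\text{a.e.}
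\]
\end{corollary}

\begin{proof}
Let $g$ be as in Theorem~\ref{one}. Then $M\nabla g$ is bounded, and $M\nabla g^{-1}\le CM^2\nabla f^{-1}\le C\lambda$ on $G^*$. Apply the theorem to $g^{-1}$ at the level $C\lambda$, and call the result $v^{-1}$.
\end{proof}

\noindent\textbf{Overview of the proof of Theorem \ref{one}.}
We triangulate $\R^2\setminus G$ so that the image of every edge is short. These images may be too irregular to be reparametrized without spoiling the inverse. We therefore pass to the dual grid, which consists of one tripod in each triangle, and map each tripod onto three hyperbolic rays in the image of its triangle. The cells of the dual grid then carry Lipschitz boundary data, which we extend. Both steps preserve the following property of the inverse.

Let $D$ be a Jordan domain and $d(w)=\dist(w,\partial D)$. Let $h$ be defined on $\partial D\cup X$, where $X\subset D$. We call $h$ \emph{controlled}, with constant $C_0\ge2$, if for every $w\in X$ the set $\Sigma(w)=h(\partial D\cap B(w,C_0d(w)))$ satisfies
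\begin{align}
\dist(h(w),\Sigma(w))&\le C_0\diam\Sigma(w),\label{k1}\\
|h(w)-h(w')|&\le C_0\,\frac{\diam\Sigma(w)}{d(w)}\,|w-w'|\qquad\text{for }w'\in X\cap B(w,d(w)/C_0).\label{k2}
\end{align}
This property persists when $C_0$ is increased. It also persists, with a new absolute constant, when $h$ is followed by a \emph{regular} map, by which we mean a dilation composed with a $C$-bi-Lipschitz map.

For a map $h$ on a set $Z\subset\R^2$, and any $w_0\in\R^2$, put
\[
N_h(w_0)=\sup_{r>0}\,r^{-1}\diam h(Z\cap B(w_0,r)).
\]
If $h$ is a $W^{1,1}_{\rm loc}$-homeomorphism of $\R^2$, then $\diam h(B(w_0,r))\le\int_{\partial B(w_0,s)}|\nabla h|$ for a.e.\ $s>r$. Averaging over $s\in(r,2r)$ gives
\begin{equation}\label{NM}
N_h\le C\,M\nabla h .
\end{equation}

\begin{lemma}\label{propagate}
Let $D_j$ be disjoint Jordan domains, $X_j\subset D_j$, and $Z_0=\R^2\setminus\bigcup_jD_j$. Let $h$ be defined on $Z_0\cup\bigcup_jX_j$ and controlled in each $D_j$ with constant $C_0$. Then $N_h\le C(C_0)\,N_{h|Z_0}$ everywhere.
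\end{lemma}

\begin{proof}
Put $N=N_{h|Z_0}(w_0)$, and let $w,w'\in B(w_0,r)$ lie in the domain of $h$. If $w\in X_j$, then $\diam\Sigma(w)\le N(r+C_0d(w))$. Suppose that one of the points, say $w$, lies in some $X_j$ and has $d(w)\ge2C_0r$. Then $w'\in X_j$, and \eqref{k2} gives $|h(w)-h(w')|\le CNr$. Otherwise \eqref{k1} places both $h(w)$ and $h(w')$ within $CNr$ of $h(Z_0\cap B(w_0,(1+2C_0^2)r))$, a set of diameter at most $CNr$.
\end{proof}

\noindent\textbf{Conformal estimates.}
Let $\gamma:\partial B\to\partial D$ be an orientation-preserving homeomorphism. Let $\psi:\bar B\to\bar D$ be the conformal homeomorphism that agrees with $\gamma$ at the three cube roots of unity. Put $E(z)=\exp(2\pi iz)$ and $\chi=\psi\circ E$. Define an increasing homeomorphism $\sigma$ of $\R$ by
\[
\gamma(E(\sigma(s)))=\chi(s),\qquad\sigma(j/3)=j/3\quad(j\in\mathbb Z).
\]
It satisfies $\sigma(s+1)=\sigma(s)+1$. By Koebe's theorem, $d(\psi(\zeta))$ is comparable to $(1-|\zeta|)|\psi'(\zeta)|$. In particular,
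\begin{equation}\label{koebe}
C^{-1}d(w)\le t\,|\chi'(s+it)|\le Cd(w)\qquad\text{for }w=\chi(s+it),\ 0<t\le1.
\end{equation}

\begin{lemma}\label{conf}
There is $C_1$ such that $S(w)=\gamma^{-1}(\partial D\cap B(w,C_1d(w)))$ and $\omega(w)=\diam S(w)$ have the following properties.
\begin{enumerate}
\item[(a)] If $|\psi^{-1}(w)|\le E(i/24)$, in particular if $|\psi^{-1}(w)|\le1/2$, then $\omega(w)\ge1/C$.
\item[(b)] If $w=\chi(s+it)$ with $0<t\le1$, then
\[
\sigma(s+t)-\sigma(s-t)\le C\omega(w),\qquad\dist\big(E(\sigma(s)),S(w)\big)\le C\omega(w).
\]
\item[(c)] For the same $w$, we have $d(w)\le C\diam\chi(I)$ for $I=[s+\frac t2,s+t]$ and for $I=[s-t,s-\frac t2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first recall a classical estimate. If an arc $\Lambda\subset\partial B$ has harmonic measure at least $\kappa>0$ at $\psi^{-1}(w)$, then
\begin{equation}\label{hm}
\dist(w,\psi(\Lambda))\le4^{1/\kappa}d(w),\qquad\diam\psi(\Lambda)\ge c(\kappa)\,d(w).
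\end{equation}
To see this, normalize so that $w=\psi(0)=0$ and $d(w)=1$. On $\partial B$ the function $\log|\psi|$ is nonnegative, and its mean is $\log|\psi'(0)|\le\log4$. So some $b\in\psi(\Lambda)$ has $1\le|b|\le4^{1/\kappa}$. On $\partial B$ we then have $|\psi-b|\le2\cdot4^{1/\kappa}|\psi|$. If $\diam\psi(\Lambda)<1$, the subharmonicity of $\log|\psi-b|$ yields
\[
0\le\log|b|\le\kappa\log\diam\psi(\Lambda)+\log(8\cdot4^{1/\kappa}).
\]
This proves \eqref{hm}.

All arcs used below have harmonic measure at least an absolute constant $\kappa$. Take $C_1=2\cdot4^{1/\kappa}$. Then (c) follows from \eqref{hm}. In case (a), \eqref{hm} shows that $S(w)$ meets each of the three closed arcs between the cube roots of unity. Hence its diameter is bounded below.

For $t\ge1/24$, (b) follows from (a). For $t<1/24$, \eqref{hm} provides $s_1\in[s-2t,s-t]$ and $s_2\in[s+t,s+2t]$ with $E(\sigma(s_1)),E(\sigma(s_2))\in S(w)$. Since $s_2-s_1<1/3$, the normalization of $\sigma$ gives $\sigma(s_2)-\sigma(s_1)\le2/3$. This difference is therefore comparable to the chord $|E(\sigma(s_2))-E(\sigma(s_1))|$, which is at most $\omega(w)$. Both claims follow.
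\end{proof}

We will use that
\begin{equation}\label{near}
S(w')\subset\gamma^{-1}\big(\partial D\cap B(w,3C_1d(w))\big)\qquad\text{if }|w'-w|\le d(w)/2 .
\end{equation}
The next lemma uses the construction of Kovalev \cite{Ko1,Ko2}, who proved the Lipschitz bound and, for bi-Lipschitz data, a uniform bound for the inverse. We need a pointwise bound for the inverse.

\begin{lemma}[Cells]\label{cell}
If $\gamma$ is $L$-Lipschitz, it extends to a $CL$-Lipschitz homeomorphism $\hat\gamma:\bar B\to\bar D$ whose inverse is controlled.
\end{lemma}

\begin{proof}
We use the Beurling--Ahlfors extension of $\sigma$. For $0<t\le1$ put
\[
\alpha=\frac1t\int_{s-t}^s\sigma,\qquad\beta=\frac1t\int_s^{s+t}\sigma,\qquad\Phi(s+it)=\frac{\alpha+\beta}2+i(\beta-\alpha),
\]
and let $\Phi=\sigma$ for $t=0$. Then $\Phi$ is continuous and commutes with the translation by $1$. Also $\Phi(s+i)=s+c+i$ for a real constant $c$. We have
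\begin{align*}
t\alpha_s&=\sigma(s)-\sigma(s-t),&-t\alpha_t&=\alpha-\sigma(s-t),\\
t\beta_s&=\sigma(s+t)-\sigma(s),&t\beta_t&=\sigma(s+t)-\beta .
\end{align*}
These four numbers lie between $m/2$ and $m^+$, where
\[
m=\min\{\sigma(s+t)-\sigma(s+\tfrac t2),\ \sigma(s-\tfrac t2)-\sigma(s-t)\},\qquad m^+=\sigma(s+t)-\sigma(s-t).
\]
Let $\xi=(\xi_1,\xi_2)$ be a unit vector. If $\xi_1\xi_2\ge0$, then $|\partial_\xi\beta|\ge m/(2t)$. Otherwise $|\partial_\xi\alpha|\ge m/(2t)$. Thus
\begin{equation}\label{BA}
m/(Ct)\le|\partial_\xi\Phi|\le Cm^+/t .
\end{equation}
Moreover, one of $\alpha,\beta$ is strictly monotone along every segment, so $\Phi$ is injective on the strip $0\le t\le1$. It maps the strip into itself, because $\beta-\alpha$ increases with $t$ from $0$ to $1$.

Define $\hat\Phi$ by $\hat\Phi\circ E=E\circ\Phi$ on the annulus $e^{-2\pi}\le|\zeta|\le1$, and extend it by a rotation to the inner disc. It is a continuous injection of $\bar B$ into itself that maps $\partial B$ onto $\partial B$, hence a homeomorphism. The map $\hat\gamma=\psi\circ\hat\Phi^{-1}$ extends $\gamma$.

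Let $w=\chi(s+it)$ with $0<t<1$. Lemma~\ref{conf}(c) gives $d(w)\le CLm$, and Lemma~\ref{conf}(b) gives $m^+\le C\omega(w)$. On the strip, $|E'|$ is comparable to $1$. So \eqref{koebe} and \eqref{BA} yield
\begin{equation}\label{der}
|\nabla\hat\gamma(\hat\gamma^{-1}(w))|\le CL,\qquad|\nabla\hat\gamma^{-1}(w)|\le C\omega(w)/d(w).
\end{equation}
Also $|\hat\gamma^{-1}(w)-E(\sigma(s))|\le Cm^+$, so that $\dist(\hat\gamma^{-1}(w),S(w))\le C\omega(w)$.

On the inner disc, $|\psi'|$ is comparable to $d(w)\le CL$, and $\omega(w)\ge1/C$. The same estimates therefore hold there. Hence $\hat\gamma$ is $CL$-Lipschitz and \eqref{k1} holds. Integrating \eqref{der} along segments and using \eqref{near} gives \eqref{k2}.
\end{proof}

Let $Y\subset\bar B$ be the union of the three radii that end at the cube roots of unity.

\begin{lemma}[Tripods]\label{tripod}
Suppose that $\len\gamma\big(E([\frac j3,\frac j3+t])\big)\le Lt$ for $j=0,1,2$ and $0<t\le1$. Then $\gamma$ extends to a homeomorphism $\hat\gamma:\bar B\to\bar D$ that is $CL$-Lipschitz on $Y$, and the restriction of $\hat\gamma^{-1}$ to $\partial D\cup\hat\gamma(Y)$ is controlled.
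\end{lemma}

\begin{proof}
Consider the radius $[0,1]$; the other two are treated alike. For $0\le r<1$ put $w=\psi(r)$ and $\ell(r)=\int_r^1|\psi'|$. We claim that
\begin{equation}\label{ray}
d(w)\le\ell(r)\le CL\,\omega(w).
\end{equation}
The first inequality is clear. If $r=E(it)$ with $t\le1$, then \eqref{koebe} and Lemma~\ref{conf} give
\[
\ell(r)=\int_0^t|\chi'(i\tau)|\,d\tau\le C\int_0^t\len\chi([\tfrac\tau2,\tau])\,\frac{d\tau}\tau\le C\len\chi([0,t])\le CL\sigma(t)\le CL\,\omega(w).
\]
On $[0,e^{-2\pi}]$ we have $|\psi'|\le C\diam D\le CL$ and $\omega\ge1/C$. This proves \eqref{ray}.

Since $\omega\le2$, there is an absolute $C_2$ with $\ell(0)\le C_2L$. Define
\[
\theta(r)=\frac{\ell(r)}{C_2L}+\Big(1-\frac{\ell(0)}{C_2L}\Big)\max(1-2r,0),\qquad\hat\gamma(1-\theta(r))=\psi(r).
\]
The function $\theta$ decreases strictly from $1$ to $0$, and $|\theta'|\ge|\psi'|/(C_2L)$. So $\hat\gamma$ is $C_2L$-Lipschitz on the radius. By \eqref{ray} and Lemma~\ref{conf}(a),
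\[
\theta(r)\le C\omega(w),\qquad\frac{|\theta'(r)|}{|\psi'(r)|}\le\frac1{C_2L}+\frac{2\cdot1_{\{r<1/2\}}}{|\psi'(r)|}\le\frac{C\omega(w)}{d(w)} .
\]
Lemma~\ref{conf} also gives $\dist(1,S(w))\le C\omega(w)$. Together with the first estimate this proves \eqref{k1}.

Any two points of $Y$ are joined within $Y$ by a path whose length is at most twice their distance. By Koebe's distortion theorem, points $w,w'\in\psi(Y)$ with $|w-w'|\le d(w)/C$ are therefore joined in $\psi(Y)\cap B(w,d(w)/2)$ by an arc of length at most $C|w-w'|$. The second estimate and \eqref{near} now give \eqref{k2}.

Finally, $\psi^{-1}\circ\hat\gamma$ maps the boundary of each of the three sectors homeomorphically onto itself. The sectors are convex, so we can extend this map to them by coning.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Let $U=\R^2\setminus G$, an open set, and let $\delta=\dist(\cdot,G)$.

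\emph{Step 1: the triangulation.} Join the center of each Whitney square of $U$ to all vertices of Whitney squares that lie on its boundary. This gives a locally finite triangulation of $U$ with finitely many shapes of triangles. Each vertex has at most $N$ neighbors, with $N$ absolute. For a small absolute $c$, we may move every vertex $a$ to any point $a'$ of $B_a=B(a,c\,\delta(a))$. The result is still a triangulation of $U$, with angles bounded below and with $\diam T$ comparable to $\delta$ on each triangle $T$.

We choose the new vertices by averaging, as in \cite{HP}. For an edge $[a,b]$ let $\ell(a',b')=\len f([a',b'])$. By Fubini's theorem, and since $B(a,2\delta(a))$ contains a point of $G$,
\[
\fint_{B_a}\fint_{B_b}\ell\le C\delta(a)\fint_{B(a,2\delta(a))}|\nabla f|\le C\lambda\,\delta(a).
\]
Move the vertices one at a time. When it is the turn of $a$, impose one condition for each neighbor $b$. If $b$ has not yet been moved, require $\fint_{B_b}\ell(a',\cdot)\le2N\fint_{B_a}\fint_{B_b}\ell$. If it has, require $\ell(a',b')\le2N\fint_{B_a}\ell(\cdot,b')$. By Chebyshev's inequality these conditions exclude at most half of $B_a$. Every edge $e$ of the resulting triangulation satisfies $\len f(e)\le C\lambda|e|$.

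Apply the one-dimensional weak type inequality to the measure on $e$ given by the length of images. It provides a point $x_e$ in the middle third of $e$ with $\len f(e\cap B(x_e,t))\le C\lambda t$ for all $t>0$. The other edges stay at distance at least $|e|/C$ from $x_e$. Hence, for both triangles $T$ containing $e$,
\begin{equation}\label{junction}
\len f(\partial T\cap B(x_e,t))\le C\lambda t\qquad\text{for all }t>0 .
\end{equation}

\emph{Step 2: the tripods.} For each triangle $T$, coning from its barycenter $c_T$ gives a regular orientation-preserving map $\tau_T:\bar B\to T$ that carries $Y$ onto the three segments $[c_T,x_e]$. By \eqref{junction}, Lemma~\ref{tripod} applies to $\gamma=f\circ\tau_T|_{\partial B}$ with $L=C\lambda\diam T$. Put $f_1=\hat\gamma\circ\tau_T^{-1}$ on $T$ and $f_1=f$ on $G$.

The map $f^{-1}\circ f_1$ sends each triangle onto itself and fixes its boundary. It moves a point $x$ by at most $C\delta(x)$. So $f_1$ is an orientation-preserving homeomorphism of $\R^2$. It is $C\lambda$-Lipschitz on each segment $[c_T,x_e]$. Let $Z$ be the image under $f_1$ of the union of $G$ and all these segments. Lemma~\ref{propagate}, applied to the domains $f(\operatorname{int}T)$, gives
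\[
N_{f_1^{-1}|Z}\le CN_{f^{-1}} .
\]

\emph{Step 3: the cells.} The segments $[c_T,x_e]$ cut $U$ into closed polygons $P_a$, one around each vertex $a$. Each $P_a$ is a union of boundedly many triangles with vertices $a,x_e,c_T$, whose angles are bounded below. So there is a regular orientation-preserving map $\tau_a:\bar B\to P_a$. Apply Lemma~\ref{cell} to $\gamma=f_1\circ\tau_a|_{\partial B}$, with $L=C\lambda\diam P_a$. Put $g=\hat\gamma\circ\tau_a^{-1}$ on $P_a$ and $g=f$ on $G$.

As in Step 2, $g$ is an orientation-preserving homeomorphism of $\R^2$. The complement of the domains $f_1(\operatorname{int}P_a)$ is $Z$. Lemma~\ref{propagate} and \eqref{NM} therefore give
\[
N_{g^{-1}}\le CN_{f_1^{-1}|Z}\le CN_{f^{-1}}\le CM\nabla f^{-1}.
\]
Thus the difference quotients of $g^{-1}$ are dominated by the locally integrable function $CM\nabla f^{-1}$. This proves both assertions about $g^{-1}$.

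The map $g$ is locally $C\lambda$-Lipschitz in $U$. It is $C\lambda$-Lipschitz on $G$ by \eqref{NM}. Splitting any segment at its first and last points in $G$, we see that $g$ is $C\lambda$-Lipschitz on $\R^2$. Finally, $|\nabla g|=|\nabla f|\le M\nabla f$ a.e.\ on $G$, while $\lambda<M\nabla f$ on $U$.
\end{proof}

\subsection{Any dimension}

For a Lipschitz map $u:\R^n\to\R^n$, let $Z_u$ be the set of points $x$ such that $u(x')=u(x)$ for some $x'\ne x$. This set is $\sigma$-compact. For fixed $\varrho$ put $b_u=\dist(\nabla u,R_\varrho)+1_{Z_u}$.

\begin{theorem}\label{high}
Let $n\ge2$ and $\varrho,L\ge1$. There are $\varrho'=\varrho'(n,\varrho)$ and $\eta=\eta(n,\varrho,L)>0$ with the following property. Let $u:\R^n\to\R^n$ be $L$-Lipschitz and equal to $Ax$ outside a bounded set, where $A\in R_\varrho$. Then some $\varrho'$-bi-Lipschitz orientation-preserving homeomorphism $v$ of $\R^n$ agrees with $u$ on $\{Mb_u\le\eta\}$.
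\end{theorem}

\begin{proof}
\emph{Step 1: local models.} We claim that for each $\varepsilon>0$ there is $\eta\in(0,\frac1{2\varrho})$ such that the following holds for every $L$-Lipschitz $u$. If $Mb_u(x_0)\le\eta$ and $r>0$, then $|u-h|\le\varepsilon r$ on $B(x_0,r)$ for some orientation-preserving $\varrho$-bi-Lipschitz homeomorphism $h$ of $\R^n$.

By scaling we may take $x_0=0=u(0)$ and $r=1$. If the claim fails, there are counterexamples $u_j$ with $b_{u_j}\to0$ in $L^1_{\rm loc}(\R^n)$. A subsequence converges locally uniformly to a map $h$. By \eqref{poly} and the weak continuity of minors, $\nabla h\in R_\varrho$ a.e.

Suppose that $h(a)=h(a')$ with $a\ne a'$. By Theorem~\ref{resh} and the stability of the degree, there are disjoint balls $V\ni a$ and $V'\ni a'$ such that $u_j(V)\cap u_j(V')$ contains a fixed ball for all large $j$. This ball lies in $u_j(V\cap Z_{u_j})$. That is impossible, because $|V\cap Z_{u_j}|\to0$ and $u_j$ is $L$-Lipschitz. So $h$ is injective. By Theorem~\ref{resh} it is a $\varrho$-bi-Lipschitz homeomorphism, a contradiction.

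\emph{Step 2: gluing.} The open set $U=\{Mb_u>\eta\}$ is bounded. Let $\delta=\dist(\cdot,U^c)$. By Step 1, for any given $\varepsilon>0$ we can choose $\eta$ so that every Whitney cube $Q$ of $U$ has a model $h_Q$ with $|u-h_Q|\le\varepsilon\diam Q$ on $2Q$.

Divide the cubes into families $\mathcal F_1,\dots,\mathcal F_m$, with $m=m(n)$, so that the cubes $2Q$ are disjoint within each family. Put
\[
V_j(s)=\bigcup\{sQ:\ Q\in\mathcal F_1\cup\dots\cup\mathcal F_j\},\qquad s_j=1+2^{-j}.
\]
For small $\varepsilon$ we construct, by induction on $j$, orientation-preserving and locally $L_j$-bi-Lipschitz maps $v_j:V_j(s_j)\to\R^n$ with $|v_j-u|\le\varepsilon_j\delta$. Here $L_j$ depends only on $n$ and $\varrho$, while $\varepsilon_j$ depends only on $n,\varrho,\varepsilon$ and tends to zero with $\varepsilon$. To start, put $v_1=h_Q$ on $s_1Q$ for $Q\in\mathcal F_1$.

Given $v_j$ and $Q\in\mathcal F_{j+1}$, rescale so that $Q$ is the unit cube. On $V_j(s_j)\cap2Q$ the map $h=h_Q^{-1}\circ v_j$ preserves orientation, is locally $\varrho L_j$-bi-Lipschitz, and is within $C\varrho(\varepsilon+\varepsilon_j)$ of the identity. With $s'=(s_j+s_{j+1})/2$, set
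\[
O=V_j(s')\cap s'Q,\qquad K=\overline{V_j(s_{j+1})\cap s_{j+1}Q}\subset O .
\]
There is $c=c(n)>0$ such that $h$ is defined on $\bar B(x,4c)$ for every $x\in O$. For small $\varepsilon$ we have $|h-\id|\le c/4$. Then each point of $B(x,3c)$ has degree one, and hence exactly one preimage in $B(x,4c)$. The inverse so defined on $B(x,3c)$ is $\varrho L_j$-Lipschitz, as is $h$ on $B(x,4c)$. This gives the bi-Lipschitz inequalities for pairs of points of $O$ at distance less than $c$. For the other pairs they hold with constant $2$, since $|h-\id|\le c/4$. Hence $h$ is $2\varrho L_j$-bi-Lipschitz on $O$.

The cubes are dyadic, so only finitely many pairs $(O,K)$ occur. Theorem~\ref{sullivan} gives a homeomorphism $H_Q$ of $\R^n$ that equals $h$ on $K$; take $H_Q=\id$ if $K$ is empty. Its bi-Lipschitz constant depends only on $n$ and $\varrho$, and $\sup|H_Q-\id|\to0$ as $\varepsilon\to0$, uniformly in $Q$. Define
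\[
v_{j+1}=h_Q\circ H_Q\ \text{ on }s_{j+1}Q\quad(Q\in\mathcal F_{j+1}),\qquad v_{j+1}=v_j\ \text{ on }V_j(s_{j+1}).
\]
The two definitions agree where these open sets overlap. This completes the induction.

\emph{Step 3: conclusion.} Fix $\varepsilon$ so small that all $m$ steps can be carried out. Note that $V_m(s_m)=U$. Put $v=v_m$ on $U$ and $v=u$ elsewhere. Since $|v-u|\le\varepsilon_m\delta$, the map $v$ is continuous. It is then Lipschitz, by the argument with segments used above.

Almost everywhere outside $U$ we have $\nabla v=\nabla u$ and $b_u\le\eta<\frac1{2\varrho}$, so that $\nabla v\in R_{2\varrho}$. Hence $\nabla v\in R_{\varrho'}$ a.e., with $\varrho'=\max(2\varrho,L_m)$. As $v=Ax$ outside a bounded set, $v$ has degree one. By Theorem~\ref{resh} its local degrees are positive, so it is injective and therefore a $\varrho'$-bi-Lipschitz homeomorphism.
\end{proof}

\end{document}
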